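# Simultaneous prime values of irreducible cubic forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that among any $e^{Cm}$ pairwise non-proportional irreducible binary cubic forms whose product has no fixed prime divisor, some $m$ are simultaneously prime infinitely often. The same holds for translates of such forms. In particular, there are bounded gaps between the lattice points at which $x^3+2y^3$ is prime.

## 1. Introduction

Let $F_1,\dots,F_k\in\mathbb Z[x,y]$ be irreducible and pairwise non-proportional, and suppose that their product has no fixed prime divisor. Schinzel's hypothesis predicts that
$$\#\{v\in\mathbb Z^2:\ |F_1(v)|,\dots,|F_k(v)|\text{ are all prime}\}=\infty. \tag{1.1}$$
For cubic forms, (1.1) is a theorem when $k=1$. As far as we know, no two non-proportional irreducible cubic forms have been shown to be simultaneously prime infinitely often.

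We prove that if the $F_j$ are cubic forms, or translates of cubic forms, then (1.1) holds for some subfamily of $\gg\log k$ of them. The implied constant is absolute; the full statement is in §5. Two consequences are drawn in §6:

- For some bounded $h\ge1$, the numbers $x^3+2y^3$ and $(x+h)^3+2y^3$ are both prime infinitely often.
- A positive proportion of the pairs $(x^3+ay^3,\ x^3+by^3)$ satisfy (1.1).

### 1.1. Background

Heath-Brown [HB] proved that $x^3+2y^3$ represents infinitely many primes. Heath-Brown and Moroz treated all irreducible cubic forms without a fixed prime divisor [HBM1], and then allowed the variables to lie in fixed residue classes [HBM2].

Systems made of linear forms and one quadratic form were handled by Fouvry and Iwaniec [FoI], Lam, Schindler and Xiao [LSX], Green and Sawhney [GS], and Achenjang and Woo [AW]. Results for random polynomials, such as [BST], give prime values only in a range bounded in terms of the coefficients.

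The sieve of Maynard [May] and Tao gives the weak form of (1.1) for linear polynomials. Its extension to number fields ([CHLPT], [Va]) reaches translates of full norm forms such as $x^2+y^2$. All these applications rest on a Bombieri–Vinogradov theorem. None is available for a cubic form, which takes only about $X^{2/3}$ values up to $X$. Our main task is to provide a substitute.

### 1.2. Bilinear sums in residue classes

For $|v|\le N$, the sieve weights confine $v$ to about $q$ classes modulo each $q\le N^\theta$. Each class holds a proportion $q^{-2}$ of the points. Since the Siegel–Walfisz theorem saves only powers of $\log N$, we cannot afford to lose any power of $q$.

We begin as in [HB, §§11–13], with Cauchy's inequality and the vector product of two algebraic integers. We then regard the resulting congruence conditions as a non-negative kernel on pairs of residue classes, and bound this kernel by its row sums. No power of $q$ is lost in doing so. What remains is the variance of a single coefficient sequence in residue classes, and the large sieve shows that it is small on average. The outcome is Proposition 3.3.

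This estimate misses the factorizations whose smaller factor is close to $X^{1/3}$ or $X^{1/2}$. We cross these windows with the linear sieve, and recover some of the terms that the sieve discards as bilinear sums, in the manner of Harman [Ha].

## 2. Notation

### 2.1. Shorthand

A small absolute constant $\epsilon>0$ will be fixed in §4, and $\theta=\epsilon/100$. We let $N\to\infty$ and put
$$L=\log N,\qquad X=N^3,\qquad z=e^{\sqrt L}.$$
Let $P^-(n)$ be the least prime factor of $n$. We call $n$ *rough* if $P^-(n)\ge z$. A quantity is *negligible* if it is $O_C(N^2L^{-C})$ for every $C$. Implied constants may depend on $\epsilon$, the polynomials and the fixed auxiliary functions, except in $O(\epsilon)$, where they are absolute.

### 2.2. Forms

From now on $F_j(v)=f_j(v+h_j)$, where $f_j\in\mathbb Z[x,y]$ is an irreducible cubic form and $h_j\in\mathbb Z^2$. The $F_j$ are pairwise non-proportional, and $F=F_1\cdots F_k$ has no fixed prime divisor.

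For squarefree $d$, let $\varrho_j(d)$ and $\varrho_F(d)$ be the densities of the $v$ with $d\mid F_j(v)$ and $d\mid F(v)$ respectively. Then $\varrho_F(p)<1$ and $\varrho_F(p)\le 3k/p$. The prime ideal theorem gives
$$\sum_{p\le t}\varrho_j(p)=\log\log t+\text{const}+O(1/\log t). \tag{2.1}$$
By Bézout's theorem, two of the $F_j$ have at most $9$ common zeros modulo a large prime.

A function of $v$ is *moderate* if it is $O(L^{O(1)}\tau(F(v))^{O(1)})$. By the standard divisor bound for polynomial values, every moment of such a function over $|v|\ll N$, $F(v)\neq0$, is $O(N^2L^{O(1)})$. So, by Cauchy's inequality, its sum over any $O(N^2e^{-c\sqrt L})$ of these points is negligible.

### 2.3. Ideals

Let $f$ be one of the $f_j$. Let $\vartheta$ be a root of $f(x,1)$, and put $K=\mathbb Q(\vartheta)$ and $\mathfrak d=(1,\vartheta)$. For $v=(x,y)$ write $\xi_v=x-\vartheta y$. Then $\mathfrak a_v=\xi_v\mathfrak d^{-1}$ is an integral ideal of norm $|f(v)|$.

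An ideal is *rough* if its norm is rough, and *primitive* if no rational prime divides it. Suppose that $v$ is primitive and $f(v)$ is rough. Then all divisors of $\mathfrak a_v$ are primitive, and the norm maps them bijectively onto the divisors of $|f(v)|$.

Hecke characters of $K$ are taken to be unitary and trivial on the diagonal $\mathbb R_{>0}$. The *complexity* of a character is the largest of the norm of its modulus and the absolute values of its archimedean parameters. A function $c$ on ideals *oscillates* if, for every $C$, every $t\le X$ and every $\chi$ of complexity at most $L^C$,
$$\sum_{\operatorname{Nm}\mathfrak n\le t}c(\mathfrak n)\chi(\mathfrak n)\ll_C tL^{-C}.$$
A function $c$ on the integers oscillates if $c\circ\operatorname{Nm}$ does.

## 3. Postulates

### 3.1. Statements

Fix $f$, and let $\varrho$ be its density function. Let $(a_n)$ be a non-negative sequence supported on rough integers $n\asymp X$. Let $\varpi$ be a positive measure of total mass $M$, supported on real numbers $t\asymp X$. The sieve argument in §4 uses only the following two properties.

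**(a)** With $e$ running over rough squarefree integers and $I$ over intervals, the sum
$$\sum_{e\le X^{2/3-\epsilon}}\ \max_I\Big|\sum_{n\in I,\ e\mid n}a_n-\varrho(e)\varpi(I)\Big|$$
is negligible.

**(b)** Let $b$ and $c$ be bounded real functions supported on rough integers. If $c$ oscillates and is supported in $[X^{1/3+\epsilon},X^{1/2-\epsilon}]$, then
$$\sum_{n_1,n_2}b(n_1)c(n_2)a_{n_1n_2}$$
is negligible.

### 3.2. Verification

We use Maynard's weights, written in an orthogonal basis. Put $R=N^{\theta/4}$. For rough squarefree $r$ define
$$g_j(r)=\prod_{p\mid r}\frac{\varrho_j(p)}{1-\varrho_j(p)},\qquad 
\psi_{j,r}(v)=\prod_{p\mid r}\frac{\varrho_j(p)-1_{p\mid F_j(v)}}{1-\varrho_j(p)}.$$
Let $T$ be a continuous real function on $[0,\infty)^k$ that vanishes when $t_1+\dots+t_k\geq1$. Put
$$y(\mathbf r)=T\Big(\frac{\log r_1}{\log R},\dots,\frac{\log r_k}{\log R}\Big),$$
$$Y(v)=\sum_{\mathbf r}y(\mathbf r)\prod_j\psi_{j,r_j}(v),\qquad 
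Y_i(v)=\sum_{\mathbf r}y(\mathbf r)g_i(r_i)\prod_{j\ne i}\psi_{j,r_j}(v).$$
If $F_i(v)$ has no prime factor up to $R$, then $Y(v)=Y_i(v)$.

Multiplying out, we get
$$Y(v)^2=\sum_{\mathbf e}\lambda(\mathbf e)\prod_j1_{e_j\mid F_j(v)}, \tag{3.1}$$
where the $e_j$ are rough and squarefree, $e_1\cdots e_k\le R^2$, and $\lambda(\mathbf e)\ll L^{O(1)}\tau(e_1\cdots e_k)^{O(1)}$. The same holds for $Y_i^2$, with $e_i=1$.

Let $\mathbb E$ denote expectation when the symbols $1_{p\mid F_j(v)}$ are replaced by independent Bernoulli variables with means $\varrho_j(p)$. Thus $\mathbb E Y^2=\sum_{\mathbf e}\lambda(\mathbf e)\prod_j\varrho_j(e_j)$.

Choose a closed disc $|u-u_0|\le\eta$ in $\mathbb R^2$ on which no $f_j$ vanishes, and let $\Phi(u)=\max(0,\eta-|u-u_0|)$. Define
$$\nu(v)=\Phi(v/N)\,1_{F(v)\text{ rough}}\,Y(v)^2,\qquad 
\nu_i(v)=\Phi(v/N)\,1_{F(v)\text{ rough}}\,Y_i(v)^2,$$
$$V=\prod_{p<z}(1-\varrho_F(p)),\qquad M_0=VN^2\int\Phi.$$

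**Lemma 3.1.** *For each $i$, the sequence $a_n=\sum_{|F_i(v)|=n}\nu_i(v)$ satisfies* (a) *and* (b) *with $f=f_i$ and $M=M_0\,\mathbb EY_i^2$. Moreover, $\sum_v\nu(v)-M_0\,\mathbb EY^2$ is negligible.*

The proof occupies the rest of this section. Translate $v$ so that $F_i=f$. This moves the disc by $O(1/N)$, which does no harm. Let $\varpi$ be the image of the measure $V\,\mathbb EY_i^2\,\Phi(u/N)\,du$ under $u\mapsto|f(u)|$.

The fundamental lemma [FI, Ch. 6] provides weights $|\lambda_d^\pm|\le1$, supported on squarefree $d\le N^{\theta/2}$ composed of primes below $z$. Writing $\sigma^\pm(v)=\sum_{d\mid F(v)}\lambda_d^\pm$, they satisfy
$$\sigma^-(v)\le1_{F(v)\text{ rough}}\le\sigma^+(v),\qquad 
\sum_d\lambda_d^\pm\varrho_F(d)=V\big(1+O(e^{-c\sqrt L})\big).$$
The sum of $\sigma^+-\sigma^-$ over a box $|v|\ll N$ is therefore $O(N^2e^{-c\sqrt L})$. By §2.2 we may replace $\nu_i(v)$, in both (a) and (b), by
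$$\Phi(v/N)\sigma^+(v)Y_i(v)^2=\Phi(v/N)\sum_{d\le N^\theta}w_d(v). \tag{3.2}$$
Here $w_d$ collects the terms whose moduli have least common multiple $d$. It has the following properties.

- It is periodic modulo $d$ and is $O(L^{O(1)}\tau(d)^{O(1)})$.
- It vanishes unless $d\mid F(v)$, and so is supported on at most $d\,\tau(d)^{O(1)}$ classes.
- If $w_d(v)\ne0$, then every prime $p\ge z$ dividing $d$ divides some $F_j(v)$ with $j\ne i$.

#### 3.2.1. The linear postulate

This is the usual lattice argument; compare [Da]. For $p\ge z$, let $n_p$ be the number of roots of $f$ in $\mathbb P^1(\mathbb F_p)$. Then
$$1_{p\mid f(v)}=\sum_\Lambda1_{v\in\Lambda}-(n_p-1)1_{p\mid v},$$
where $\Lambda$ runs over the $n_p$ corresponding lattices of index $p$. Hence $1_{e\mid f(v)}$ is a combination, with coefficients $N^{o(1)}$, of the indicator functions of $N^{o(1)}$ lattices $e''\Lambda$. Here $e=e'e''$, the lattice $\Lambda$ has index $e'$, and $e'$ divides $f$ on $\Lambda$.

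The intersection of $e''\Lambda$ with a class modulo $d$ is either empty or a coset of a sublattice of $e''\Lambda$. Write $\Phi$ as an integral of indicator functions of discs, and apply Davenport's lemma [Dav] in a reduced basis. The sum of $\Phi(v/N)1_{|f(v)|\in I}$ over such a coset then differs from its expected value by
$$O\Big(1+\frac N{e''\lambda_1(\Lambda)}\Big),$$
where $\lambda_1$ is the first minimum.

Put $E=X^{2/3-\epsilon}$. Each $\Lambda$ has a shortest vector $u$ with $|u|\ll\sqrt E$. A given $u\ne0$ lies in only $N^{o(1)}$ of the lattices $\Lambda$, because $e'\mid f(u)\ne0$. Summing over $e\le E$, over $d$ and over the classes, we obtain a total error
$$\ll N^{2\theta+o(1)}\big(E+N\sqrt E\big)\ll N^{2-\epsilon}.$$

The main term for a given $e$ is
$$\Big(\int\Phi(u/N)1_{|f(u)|\in I}\,du\Big)\Big(\sum_d\lambda^+_d\varrho_F(d)\Big)\sum_{\mathbf e}\lambda(\mathbf e)\,\Delta(e,\mathbf e),$$
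where $\Delta(e,\mathbf e)$ is the density of the $v$ with $e\mid f(v)$ and $e_j\mid F_j(v)$ for all $j\ne i$. If $e$ and the $e_j$ are pairwise coprime, then $\Delta(e,\mathbf e)=\varrho(e)\prod_j\varrho_j(e_j)$. Otherwise some $p\ge z$ divides two of them, and both sides have local factor $O(p^{-2})$ at $p$. Summed over $e$ and $\mathbf e$, these terms contribute $O(N^2L^{O(1)}/z)$.

This proves (a). The same argument, with $e=1$ and with $Y$ in place of $Y_i$, evaluates $\sum_v\nu(v)$.

#### 3.2.2. The bilinear postulate

We need a large sieve inequality of the kind used in [HB, §13]. A star on a sum over $r\in(\mathbb Z/s\mathbb Z)^3$ means that $r/s$ has exact order $s$ in $\mathbb R^3/\mathbb Z^3$.

**Lemma 3.2.** *Let $G$ be a bounded function on the integer points of a cube of side $H$, and put $\widehat G(x)=\sum_\beta G(\beta)e^{2\pi i\,x\cdot\beta}$. For $1\le S\ll H$,*
$$\sum_{S<s\le2S}\ \sideset{}{^*}\sum_{r \bmod s}|\widehat G(r/s)|^2\ll(1+S^2/H)H^6.$$

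*Proof.* Use the supremum norm on $\mathbb R^3/\mathbb Z^3$. We claim that a subgroup of order $s$ has $O(1+s\rho)$ elements of norm at most $\rho$. We may assume that $\rho\le1/100$ and that one of these elements is non-zero. Let $u$ be one of largest norm $\rho'$. The translates of the set by $3ju$, for $0\le j<1/(8\rho')$, are pairwise disjoint. So the set has at most $8s\rho$ elements.

Now fix $r/s$. If $r'/s'$ lies within $2/H$ of it, then $s'r/s$ has norm at most $4S/H$. The integers $s'\in(S,2S]$ are distinct modulo $s$, so there are $O(1+S^2/H)$ choices for $s'$. Each gives $O(1)$ choices for $r'$. Our points therefore split into $O(1+S^2/H)$ sets that are $1/H$-separated. Apply the three-dimensional large sieve to each. ∎

**Proposition 3.3.** *Let $\ell:\mathfrak d\to\mathbb Z$ be a surjective linear form, and let $\Psi$ be a real Lipschitz function with compact support in $(K\otimes\mathbb R)\setminus\{0\}$. Let $b$ and $c$ be bounded real functions supported on rough primitive ideals. Suppose that $c$ oscillates and is supported on norms in $[X^{1/3+\epsilon},X^{1/2-\epsilon}]$. For a generator $\xi_0$ of the $\mathcal O_K$-module $\mathfrak d/q\mathfrak d$, put*
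$$\mathcal E(q,\xi_0)=\sum_{\substack{\xi\in\mathfrak d,\ \ell(\xi)=0\\ \xi\equiv\xi_0\ (q\mathfrak d)}}\Psi(\xi/N)\sum_{\mathfrak m\mathfrak n=\xi\mathfrak d^{-1}}b(\mathfrak m)c(\mathfrak n).$$
*Then, for every fixed $C$, the sum*
$$\sum_{q\ll N^\theta}\tau(q)^C\,q\,\max_{\xi_0}|\mathcal E(q,\xi_0)|$$
*is negligible.*

*Proof.* **Coordinates.** We may assume that $c$ is supported on one ideal class and on a range $B^3<\operatorname{Nm}\mathfrak n\le2B^3$. Put $A=N/B$ and $D_0=B^2/A$. Since $N^{1/3+\epsilon}\ll B\ll N^{1/2-\epsilon}$, we have
$$N^{3\epsilon}\ll D_0\ll BN^{-2\epsilon},\qquad A/B\gg N^{2\epsilon}. \tag{3.3}$$

Write $\mathfrak n=\beta\mathfrak b^{-1}$, with $\mathfrak b$ a fixed ideal and $\beta\in\mathfrak b$. Count the generators $\beta$ with a smooth weight $\upsilon(\beta)$ that is homogeneous of degree zero, is compactly supported in $(K\otimes\mathbb R)^\times/\mathbb R_{>0}$, and has sum $1$ over each orbit of the units. Put $G(\beta)=c(\beta\mathfrak b^{-1})\upsilon(\beta)$.

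Then $\xi=\alpha\beta$ with $\alpha\in\mathfrak a:=\mathfrak d\mathfrak b^{-1}$. On the support of $G$, all conjugates of $\beta$ have size $\asymp B$. Hence $\Psi(\alpha\beta/N)\neq0$ forces $|\alpha|\asymp A$.

Let $\mathfrak d^*$ be the largest fractional ideal on which $\ell$, extended linearly to $K$, takes integer values. Then $\mathfrak d=\mathfrak c\mathfrak d^*$ with $\mathfrak c$ integral, and $\mathfrak c$ is primitive because $\ell$ is surjective. Put $t=\operatorname{Nm}\mathfrak c$.

The pairing $\ell(\alpha\beta)$ is perfect on $\mathfrak d^*\mathfrak b^{-1}\times\mathfrak b$. Choose dual bases, so that both lattices become $\mathbb Z^3$ and $\ell(\alpha\beta)=\alpha\cdot\beta$. Then $t\mathbb Z^3\subset\mathfrak a\subset\mathbb Z^3$. The ideals $\mathfrak c\mathfrak m$ and $\mathfrak n$ are primitive, so only primitive vectors $\alpha$ and $\beta$ contribute.

Let $\mathcal C(\alpha,\beta)$ be the condition that $\alpha\in\mathfrak a$ and $\alpha\beta\equiv\xi_0\pmod{q\mathfrak d}$. It depends only on $\alpha$ modulo $tq$ and $\beta$ modulo $q$. When it holds, $\alpha$ generates $\mathfrak a/q\mathfrak a$ and $\beta$ generates $\mathfrak b/q\mathfrak b$. Consequently:

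1. each of $\alpha$ and $\beta$ determines the other modulo $q$;
2. no prime factor of $q$ divides the vector $\alpha$, since $\mathfrak c$ is primitive.

**Cauchy's inequality.** For $\alpha\ne0$, call two primitive vectors $\beta_1,\beta_2\perp\alpha$ equivalent if $\beta_1\wedge\beta_2\in\mathbb Z\alpha$. If the entries of $\alpha$ have greatest common divisor $g$, this says that $\beta_1$ and $\beta_2$ give the same point of the projective line of the lattice $\alpha^\perp$ modulo $g$. So it is an equivalence relation, and it has a single class when $\alpha$ is primitive.

Apply Cauchy's inequality in $\alpha$. By positivity, extend the sum of squares to all $\alpha\ne0$ and all equivalence classes. This gives $|\mathcal E(q,\xi_0)|^2\ll A^3\mathcal S$, where
$$\mathcal S=\sum_{\alpha\neq0}\ \sum_{\substack{\beta_1,\beta_2\perp\alpha\\ \beta_1\wedge\beta_2\in\mathbb Z\alpha}}\ \prod_{l=1,2}G(\beta_l)\,\Psi(\alpha\beta_l/N)\,1_{\mathcal C(\alpha,\beta_l)}.$$
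Write $\beta_1\wedge\beta_2=D\alpha$, so that $|D|\ll D_0$. We compare $\mathcal S$ with
$$\Theta=AB^4q^{-4},$$
which satisfies $A^3\Theta=(N^2/q^2)^2$.

If $D=0$, then $\beta_2=\pm\beta_1$. The lattice $\beta_1^\perp$ has determinant $\asymp B$ and contains $O(A^2/B)$ vectors of length $O(A)$. These terms contribute
$$O(A^2B^2)=O(\Theta q^4/D_0)=O(\Theta N^{-\epsilon}).$$

**The kernel.** Let $D\ne0$ and $Q=tq|D|$. By (3.3), $Q\ll BN^{-\epsilon}$. Put $k_D(\beta_1,\beta_2)=1$ if $\alpha=(\beta_1\wedge\beta_2)/D$ is integral and both conditions $\mathcal C(\alpha,\beta_l)$ hold, and put $k_D=0$ otherwise. Such an $\alpha$ is automatically orthogonal to $\beta_1$ and $\beta_2$. We view $k_D$ as a function on pairs of primitive classes modulo $Q$.

If $k_D(\beta_1,\beta_2)=1$, then $\beta_1\equiv\beta_2\pmod q$ by (1). So $q\mid D\alpha$, and $q\mid D$ by (2).

Now fix $\beta_1$. By (1), $\alpha$ is determined modulo $q$, so $\beta_1\wedge\beta_2$ has at most $t^3$ possible values modulo $Q$. Each value determines $\beta_2$ modulo $Q$ up to a multiple of $\beta_1$. Since $\beta_2$ is fixed modulo $q$, there remain at most $Q/q$ choices. By symmetry,
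$$\text{every row sum and every column sum of }k_D\text{ is at most }t^4|D|. \tag{3.4}$$

**Small $D$.** Let $U=L^{C_0}$, with $C_0$ large and fixed. Suppose that $0<|D|\le D_0/U$. Given $\beta_1$, the vector $\beta_2$ lies in a cylinder of length $O(B)$ and radius $O(|D|A/B)$. By (3.3), this cylinder can be covered by $O(D^2A^2/(BQ^3))$ cubes of side $Q$. By (3.4), there are therefore $O(A^2/(Bq^3))$ choices for $\beta_2$.

There are $O(B^3)$ choices for $\beta_1$ and $O(D_0/(Uq))$ choices for $D$. The contribution to $\mathcal S$ is $O(\Theta/U)$.

**Large $D$.** Now let $|D|=qj>D_0/U$. By (3.4), the number of pairs of vectors of length $O(B)$ with $k_D=1$ is
$$\ll B^6|D|Q^{-3}\ll\Theta U/j. \tag{3.5}$$
Cover the support of $G$ by $O(U^9)$ disjoint cubes $\mathcal K$ of side $B/U^3$. On a pair of cubes, $\alpha=(\beta_1\wedge\beta_2)/D$ is $O(AU)$ and varies by $O(AU^{-2})$. So the factor $\Psi(\alpha\beta_1/N)\Psi(\alpha\beta_2/N)$ varies by $O(U^{-2})$. By (3.5), replacing it by a constant on each pair of cubes costs $O(\Theta L/U)$ in all.

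Let $G_{\mathcal K}$ be the restriction of $G$ to $\mathcal K$. By Schur's test and (3.4), the pair $\mathcal K_1,\mathcal K_2$ contributes $O(|D|\,n_{\mathcal K_1}n_{\mathcal K_2})$, where
$$n_{\mathcal K}^2=\sum_{\gamma\bmod Q}\Big|\sum_{\beta\equiv\gamma\ (Q)}G_{\mathcal K}(\beta)\Big|^2
=Q^{-3}\sum_{s\mid Q}\ \sideset{}{^*}\sum_{r\bmod s}|\widehat G_{\mathcal K}(r/s)|^2.$$
Put
$$W(s)=B^{-6}\sum_{\mathcal K}\ \sideset{}{^*}\sum_{r\bmod s}|\widehat G_{\mathcal K}(r/s)|^2,$$
which depends on neither $q$ nor $\xi_0$. Sum over the pairs of cubes, use (3.5), and collect all the estimates. We obtain $|\mathcal E(q,\xi_0)|^2\ll(N^2/q^2)^2E(q)$, with
$$E(q)=N^{-\epsilon}+\frac LU+U^{10}\sum_{j\ll D_0/q}\frac1j\sum_{s\mid tq^2j}W(s).$$

**The average over $q$.** By Cauchy's inequality, the sum in the proposition is
$$\ll N^2L^{O(1)}\Big(\sum_qE(q)/q\Big)^{1/2},$$
where the exponent $O(1)$ does not depend on $C_0$.

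If $s\mid tq^2j$, write $s=s_0s_1s_2$ with $s_0\mid t$, $s_1\mid j$ and $s_2\mid q^2$. Then $s_2\ll N^{2\theta}$, and $q$ is a multiple of an integer that depends only on $s_2$ and is at least $\sqrt{s_2}$. Hence
$$\sum_{q,j}\frac{1_{s\mid tq^2j}}{qj}\ll L^2\,\tau(s)\min\big(s^{-1/2},N^\theta/s\big).$$
It is thus enough to show that
$$\sum_{s\ll BN^{-\epsilon}}\tau(s)\min\big(s^{-1/2},N^\theta/s\big)W(s) \tag{3.6}$$
is smaller than any fixed power of $1/L$.

Lemma 3.2 gives $\sum_{S<s\le2S}W(s)\ll1+S^2/B$. This range therefore contributes
$$\ll S^{\epsilon/4}\big(S^{-1/2}+N^\theta S/B\big)\ll S^{-1/3}+N^{-\epsilon/2}$$
to (3.6). This disposes of all $s>L^{C_1}$, with $C_1$ as large as we please.

For $s\le L^{C_1}$, consider the sum of $G_{\mathcal K}$ over a class modulo $s$. By roughness it vanishes unless the class generates $\mathfrak b/s\mathfrak b$. Smooth the indicator function of $\mathcal K$ at scale $BL^{-C_2}$, at a cost of $O(B^3L^{-C_2})$. The sum becomes $\sum_{\mathfrak n}c(\mathfrak n)\phi(\mathfrak n)$, where $\phi$ is a smooth function on the idèle class group modulo $s$ whose derivatives are $O(L^{O(1)})$.

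That group is the product of $\mathbb R_{>0}$ and a compact group of dimension $2$ with $O(s^3)$ components. Expand $\phi$ in the characters of the compact factor, truncate at complexity $L^{O(1)}$, and sum by parts in the norm. Since $c$ oscillates, the sum is $O(B^3L^{-C_2})$. As $C_2$ is arbitrary, $W(s)$ is smaller than any fixed power of $1/L$. This bounds (3.6). Finally, $C_0$ is arbitrary. ∎

We can now prove (b). By (3.2), the sum to be bounded is
$$\sum_{d\le N^\theta}\sum_v\Phi(v/N)\,w_d(v)\sum_{n_1n_2=|f(v)|}b(n_1)c(n_2).$$
Replace the inner sum by the sum of $b(\operatorname{Nm}\mathfrak m)c(\operatorname{Nm}\mathfrak n)$ over the factorizations $\mathfrak a_v=\mathfrak m\mathfrak n$ into primitive ideals. By §2.3, this changes only those $v$ that are divisible by a prime $p\ge z$, and there are $O(N^2/z)$ of them. Restricting $c\circ\operatorname{Nm}$ to primitive ideals preserves oscillation, since the rough ideals removed have density $O(z^{-2})$.

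Split the sum over $v$ into classes $v_0$ modulo $d$, and suppose that a prime $p$ divides both $d$ and $f(v_0)$. If $p<z$, the class contributes nothing. If $p\ge z$, then $p\le N^\theta$ divides two of the $F_j(v)$, which happens for only $O(N^2/z)$ points. So we may assume that $(f(v_0),d)=1$.

Choose $\ell$ with kernel $\Lambda_1=\mathfrak d\cap(\mathbb Q+\mathbb Q\vartheta)$, and let $t_0$ be the index of $\mathbb Z+\mathbb Z\vartheta$ in $\Lambda_1$. Choose $\Psi$ with $\Psi(\xi_v/N)=\Phi(v/N)$. Under $v\mapsto\xi_v$, the class $v_0$ becomes a union of $t_0$ cosets of $q\Lambda_1$, where $q=t_0d$. By roughness, a coset contributes only if it generates $\mathfrak d/q\mathfrak d$. Its contribution is then $w_d(v_0)\mathcal E(q,\xi_0)$.

There are at most $d\,\tau(d)^{O(1)}$ classes for each $d$. Proposition 3.3 therefore gives (b), and Lemma 3.1 is proved. ∎

## 4. Proof

Throughout this section $(a_n)$ satisfies (a) and (b), and negligible errors are suppressed. Put
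$$\delta=\operatorname*{Res}_{s=1}\zeta_K(s)\prod_{p<z}\prod_{\mathfrak p\mid p}\Big(1-\frac1{\operatorname{Nm}\mathfrak p}\Big)\sim\frac{e^{-\gamma}}{\log z},\qquad Z=\frac M{\delta\log X}.$$
The expected value of $\sum_pa_p$ is $Z$.

Let $\chi$ have complexity $L^{O(1)}$, and let $X^{1/20}\le t\le X$. We use the estimates
$$\sum_{\operatorname{Nm}\mathfrak p\le t}\chi(\mathfrak p)=1_{\chi=1}\operatorname{li}t+O(te^{-c\sqrt L}), \tag{4.1}$$
$$\sum_{\substack{\operatorname{Nm}\mathfrak n\le t\\ \mathfrak n\text{ rough}}}\chi(\mathfrak n)=1_{\chi=1}\,\delta t+O(te^{-c\sqrt L}). \tag{4.2}$$
The first is the Siegel–Walfisz theorem for Hecke characters ([Mi]; see also [Kai]). The second follows from the fundamental lemma and the convexity bound for $L(s,\chi)$, which saves a power in sums of $\chi$ over all ideals.

**Lemma 4.1.** *Let $2\le r\le4$, and let $I_1,\dots,I_r$ be fixed disjoint closed subintervals of $[1/10,1]$. Suppose that*
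$$\sum_{l\in\mathcal I}I_l\subset[1/3+2\epsilon,\ 1/2-2\epsilon]$$
*for some proper subset $\mathcal I$ of the indices. Then*
$$\sum_{\log p_l/\log X\in I_l}a_{p_1\cdots p_r}=Z\int_{\substack{u_l\in I_l\\ u_1+\dots+u_r=1}}\frac{du_1\cdots du_{r-1}}{u_1\cdots u_r}+o(Z).$$

*Proof.* Let $c_1$ be the indicator function of the products $\prod_{l\in\mathcal I}p_l$, and let $b$ be that of the products of the remaining primes. Let $\delta\kappa(t)\,dt$ be the multiplicative convolution of the measures $dt/\log t$ on $X^{I_l}$, for $l\in\mathcal I$. Explicitly,
$$\kappa(X^\sigma)=\frac1{\delta\log X}\int_{\substack{u_l\in I_l\ (l\in\mathcal I)\\ \sum u_l=\sigma}}\frac{du}{\prod_{l\in\mathcal I}u_l}.$$
If $\mathcal I=\{l\}$, the integral is read as $1_{I_l}(\sigma)/\sigma$. The function $\kappa$ is bounded and has bounded variation.

Apply (4.1) to each prime variable in turn, and apply (4.2) with partial summation. This shows that $c(n)=c_1(n)-\kappa(n)1_{n\text{ rough}}$ oscillates. By (b), our sum equals
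$$\sum_{n_1,n_2}b(n_1)\kappa(n_2)a_{n_1n_2}.$$
Here $n_1$ is squarefree and $n_1\ll X^{2/3-2\epsilon}$. By (a) and partial summation, the sum equals
$$\int\sum_{n_1}b(n_1)\varrho(n_1)\kappa(t/n_1)\,d\varpi(t).$$
Now (2.1) evaluates the inner sum, uniformly for $t\asymp X$, and gives the result. ∎

Write
$$S(e,w)=\sum_{e\mid n,\ P^-(n)\ge w}a_n,\qquad w(p)=(X^{2/3}/p)^{1/3}.$$
We have $w(p)\le p$ when $p\ge X^{1/6}$. Two applications of Buchstab's identity give $S(1,X^{1/3})=S_1-S_2+S_3$, where
$$S_1=S(1,X^{1/6}),\qquad S_2=\sum_{X^{1/6}\le p<X^{1/3}}S(p,w(p)),$$
$$S_3=\sum_{X^{1/6}\le p<X^{1/3}}\ \sum_{w(p)\le p'<p}S(pp',p').$$
Removing the composite numbers counted by $S(1,X^{1/3})$, we find that
$$\sum_pa_p\ge S_1-S_2+S_3-S_4,\qquad S_4=\sum_{X^{1/3}\le p\le X^{1/2+\epsilon}}S(p,X^{1/3}). \tag{4.3}$$

**Lemma 4.2.** *We have $S_1-S_2\ge-O(\epsilon)Z$.*

*Proof.* Use the linear sieve [FI, Chs. 11–12]. Its upper bound function is $2e^\gamma/s$ for $1\le s\le3$, and its lower bound function is $2e^\gamma\log(s-1)/s$ for $2\le s\le4$. By (2.1), the density $\varrho$ satisfies the linear sieve condition, and
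$$M\prod_{z\le p<X^u}(1-\varrho(p))\sim Ze^{-\gamma}/u.$$
Put $\mu=2/3-\epsilon$. Sift at level $X^\mu$ for $S_1$, and at level $X^\mu/p$ for $S(p,w(p))$. The remainders are negligible by (a). Hence
$$S_1\ge Z\Big(\frac{2\log(6\mu-1)}\mu+o(1)\Big),\qquad 
S_2\le Z\Big(\int_{1/6}^{1/3}\frac{2\,du}{u(\mu-u)}+o(1)\Big).$$
Both main terms equal $(3\log3+O(\epsilon))Z$. ∎

**Lemma 4.3.** *We have $S_4\le(\log2+O(\epsilon))Z$.*

*Proof.* Write $p=X^u$. If $1/3+2\epsilon\le u\le1/2-2\epsilon$, then the cofactor of $p$ is prime. By Lemma 4.1, these terms contribute at most
$$Z\int_{1/3}^{1/2}\frac{du}{u(1-u)}+o(Z)=(\log2+o(1))Z.$$
The other values of $u$ lie in two intervals of length $O(\epsilon)$. There we use $S(p,X^{1/3})\le S(p,X^{1/10})$. The upper bound sieve and (a) show that the total is $O(\epsilon)Z$. ∎

**Lemma 4.4.** *We have $S_3\ge(0.91-O(\epsilon))Z$.*

*Proof.* Write $p=X^{u_1}$ and $p'=X^{u_2}$, so that
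$$1/6\le u_1<1/3,\qquad (2/3-u_1)/3\le u_2<u_1. \tag{4.4}$$
In this region $u_2\ge1/9$ and $1/3\le u_1+u_2\le2/3$. Keep only the integers $pp'p_3$ with $p'<p_3$, and the integers $pp'p_3p_4$ with $p'<p_3<p_4$.

Discard the terms for which $u_1+u_2$ is within $3\epsilon$ of $1/3$, $1/2$ or $2/3$. Exhaust the rest of each region by finitely many small disjoint boxes on which no two exponents coincide. Lemma 4.1 applies to each box, with $\mathcal I$ equal to $\{1,2\}$ or to its complement. Integrating over the remaining exponents, we get
$$\frac{S_3}Z\ge\iint_{(4.4)}\frac{1+\log^+(u-1)}u\,\frac{du_1\,du_2}{u_1u_2^2}-O(\epsilon),\qquad u=\frac{1-u_1-u_2}{u_2}.$$
In the region (4.4) we have $1\le u\le5$. On this interval, $(1+\log^+(u-1))/u\ge0.47$. Finally,
$$\iint_{(4.4)}\frac{du_1\,du_2}{u_1u_2^2}=\int_{1/6}^{1/3}\Big(\frac3{2/3-u_1}-\frac1{u_1}\Big)\frac{du_1}{u_1}=\frac92\log3-3>1.94,$$
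and $0.47\cdot1.94>0.91$. ∎

**Proposition 4.5.** *If $\epsilon$ is a sufficiently small absolute constant, then $\sum_pa_p\ge Z/5$ for large $N$, up to a negligible error.*

*Proof.* Insert Lemmas 4.2–4.4 into (4.3), and note that $0.91-\log2>0.21$. ∎

We now fix such an $\epsilon$.

## 5. Conclusion

**Main Theorem.** *There is an absolute constant $C$ with the following property. Let $m\ge1$ and $k\ge e^{Cm}$. For $1\le j\le k$, let $F_j(v)=f_j(v+h_j)$, where $f_j\in\mathbb Z[x,y]$ is an irreducible cubic form and $h_j\in\mathbb Z^2$. Suppose that the $F_j$ are pairwise non-proportional and that their product has no fixed prime divisor.*

*Let $\Gamma\subset\mathbb R^2$ be a non-empty open cone. Then, for all large $N$, there are at least $N^2(\log N)^{-O(1)}$ points $v\in\Gamma\cap\mathbb Z^2$ with $|v|\le N$ at which at least $m$ of the numbers $|F_j(v)|$ are prime.*

*Proof.* Take the support of $\Phi$ inside $\Gamma$ and inside the unit disc. Following [May], put
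$$I=\int T^2,\qquad J_i=\int\Big(\int T\,dt_i\Big)^2\prod_{j\ne i}dt_j.$$
By [May, Proposition 4.3], for large $k$ there is a Riemann-integrable $T$ supported on the simplex with
$$\sum_iJ_i>(\log k-2\log\log k-2)\,I.$$
Approximating in $L^2$, we may take $T$ as in §3.2 with $I>0$ and $\sum_iJ_i\ge\frac12I\log k$.

Put $\mathcal L=e^{-\gamma}\log R/\log z$. For fixed $s>0$, (2.1) gives
$$\sum_{p\ge z}\varrho_j(p)p^{-s/\log R}=\int_{\log z}^\infty e^{-sy/\log R}\,\frac{dy}y+o(1)=\log(\mathcal L/s)+o(1).$$
Hence $\sum_rg_j(r)r^{-s/\log R}\sim\mathcal L/s$, where $r$ runs over rough squarefree integers. Consider the measure that places mass $g_j(r)/\mathcal L$ at $\log r/\log R$. By the continuity theorem for Laplace transforms [Fe, §XIII.1], it converges vaguely to Lebesgue measure on $[0,\infty)$.

Since $\mathbb E\psi_{j,r}\psi_{j,r'}=1_{r=r'}\,g_j(r)$, and the variables for different $j$ are independent, we deduce that
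$$\mathbb EY^2=\sum_{\mathbf r}y(\mathbf r)^2\prod_jg_j(r_j)=(I+o(1))\mathcal L^k,$$
$$\mathbb EY_i^2=\sum_{(r_j)_{j\ne i}}\Big(\sum_{r_i}y(\mathbf r)g_i(r_i)\Big)^2\prod_{j\ne i}g_j(r_j)=(J_i+o(1))\mathcal L^{k+1}.$$
We have $M_0\gg N^2L^{-O(1)}$, so negligible errors can be absorbed. Lemma 3.1 gives
$$\sum_v\nu(v)=(I+o(1))M_0\mathcal L^k.$$

When $|F_i(v)|$ is prime, $\nu(v)=\nu_i(v)$. Also $\mathcal L/(\delta\log X)\sim\log R/\log X=\theta/12$. So Lemma 3.1 and Proposition 4.5 give
$$\sum_{v:\ |F_i(v)|\text{ prime}}\nu(v)\ge\Big(\frac\theta{60}J_i+o(1)\Big)M_0\mathcal L^k.$$
Let $\pi(v)$ be the number of $i$ for which $|F_i(v)|$ is prime. Summing over $i$, we get
$$\sum_v\pi(v)\nu(v)\ge\Big(\frac{\theta\log k}{120}+o(1)\Big)\sum_v\nu(v)\ge m\sum_v\nu(v),$$
provided that $C$ is large in terms of the absolute constant $\theta$. Since $\pi(v)\le k$, it follows that
$$\sum_{v:\ \pi(v)\ge m}\nu(v)\ge\frac1k\sum_v\nu(v)\gg N^2L^{-O(1)}.$$
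The function $\nu$ is moderate, so $\sum_v\nu(v)^2\ll N^2L^{O(1)}$. Cauchy's inequality completes the proof. ∎

## 6. Final remarks

By the pigeonhole principle, some fixed set of $m$ of the $F_j$ satisfies (1.1). We record two cases.

**Corollary 6.1.** *For each $m$ there is an $H_m$, depending only on $m$, with the following property. Let $f$ be an irreducible binary cubic form with no fixed prime divisor. Then there are integers $0=h_1<\dots<h_m\le H_m$ such that*
$$f(x+h_1,y),\ \dots,\ f(x+h_m,y)$$
*are all prime for infinitely many $(x,y)\in\mathbb Z^2$.*

*Proof.* Let $k=\lceil e^{Cm}\rceil$ and $W=\prod_{p\le3k}p$. Apply the theorem to $F_j(x,y)=f(x+jW,y)$, in a cone on which $f>0$. Modulo a prime $p\le3k$, every $F_j$ agrees with $f$. Modulo a prime $p>3k$, their product has at most $3kp<p^2$ zeros. So the product has no fixed prime divisor. After translating $x$, we may take $H_m=kW$. ∎

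**Corollary 6.2.** *There is an absolute constant $k_0$ such that any $k_0$ distinct non-cube integers include two, $a$ and $b$, for which $x^3+ay^3$ and $x^3+by^3$ are both prime infinitely often. Among any $n$ distinct non-cubes, a proportion at least $1/(k_0-1)-O(1/n)$ of the pairs have this property.*

*Proof.* The product of the forms equals $1$ at $(1,0)$, so it has no fixed prime divisor. Apply the theorem with $m=2$, in a narrow cone about the positive $x$-axis. The second assertion follows from Turán's theorem. ∎

As in the linear case, the argument does not identify which members of the family are simultaneously prime, so (1.1) remains open for any prescribed pair of cubic forms. The constant $C$ is computable, although we have made no attempt to keep it small. The threshold for $N$ is ineffective, because of Siegel's theorem in (4.1).

## References

[AW] N. Achenjang and K. Woo, *Prime values of linear forms and a quadratic form: one proof and two arithmetic applications*, arXiv:2611.16062.

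[BST] T. Browning, E. Sofos and J. Teräväinen, *Bateman–Horn, polynomial Chowla and the Hasse principle with probability 1*, arXiv:2212.10373.

[CHLPT] A. Castillo, C. Hall, R. J. Lemke Oliver, P. Pollack and L. Thompson, *Bounded gaps between primes in number fields and function fields*, Proc. Amer. Math. Soc. 143 (2015), 2841–2856.

[Da] S. Daniel, *On the divisor-sum problem for binary forms*, J. Reine Angew. Math. 507 (1999), 107–129.

[Dav] H. Davenport, *On a principle of Lipschitz*, J. London Math. Soc. 26 (1951), 179–183.

[Fe] W. Feller, *An introduction to probability theory and its applications*, Vol. II, 2nd ed., Wiley, 1971.

[FI] J. Friedlander and H. Iwaniec, *Opera de cribro*, Amer. Math. Soc., 2010.

[FoI] É. Fouvry and H. Iwaniec, *Gaussian primes*, Acta Arith. 79 (1997), 249–287.

[GS] B. Green and M. Sawhney, *Primes of the form $p^2+nq^2$*, arXiv:2410.04189.

[Ha] G. Harman, *Prime-detecting sieves*, Princeton Univ. Press, 2007.

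[HB] D. R. Heath-Brown, *Primes represented by $x^3+2y^3$*, Acta Math. 186 (2001), 1–84.

[HBM1] D. R. Heath-Brown and B. Z. Moroz, *Primes represented by binary cubic forms*, Proc. London Math. Soc. 84 (2002), 257–288.

[HBM2] D. R. Heath-Brown and B. Z. Moroz, *On the representation of primes by cubic polynomials in two variables*, Proc. London Math. Soc. 88 (2004), 289–312.

[Kai] W. Kai, *Notes on Mitsui's Prime Number Theorem with Siegel zeros*, arXiv:2209.11816.

[LSX] P. C.-H. Lam, D. Schindler and S. Y. Xiao, *On prime values of binary quadratic forms with a thin variable*, arXiv:1809.10755.

[May] J. Maynard, *Small gaps between primes*, Ann. of Math. 181 (2015), 383–413.

[Mi] T. Mitsui, *Generalized prime number theorem*, Japan. J. Math. 26 (1956), 1–42.

[Va] A. Vatwani, *Bounded gaps between Gaussian primes*, J. Number Theory 171 (2017), 449–473.
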